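\documentclass[12pt,oneside]{amsart}
\usepackage{latexsym,amsfonts,amssymb}

\title{Higher representation rings and their characters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Exa}[Thm]{Example}
\newenvironment{Pf}[1]{\par\noindent{\sc Proof#1:}}{\qed\par\medskip}

\newcommand{\on}[1]{\operatorname{#1}}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\LL}{\mathbb L}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\Rep}{\mathcal{R}ep}
\newcommand{\Perf}{\on{Perf}}
\newcommand{\Cl}{\on{Cl}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\Aut}{\on{Aut}}
\newcommand{\tr}{\on{tr}}
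\newcommand{\ev}{\on{ev}}
\newcommand{\id}{\on{id}}
\newcommand{\eps}{\epsilon}
\newcommand{\uchi}{\widetilde\chi}
\newcommand{\inv}{^{-1}}

\begin{document}

\begin{abstract}
Let $E$ be Morava $E$-theory of height $n$ at a prime $p$. An action of a
finite group $G$ on a perfect $E$-module has a character, which is a function
on commuting $(n+1)$-tuples in $G$ and generalizes the $2$-character of Ganter
and Kapranov. We compute the Grothendieck ring of these actions modulo
nilpotents. The kernel of the character map is the nilradical, and the
characters span exactly the class functions invariant under
$SL_{n+1}(\ZZ_p)$. Their values are cyclotomic integers, and they obey the
Hopkins--Kuhn--Ravenel induction formula. For a cyclic $p$-group the ring
itself is the Burnside ring. We deduce that the complexified Grothendieck ring
of compact modules over $G$-equivariant $K$-theory is, modulo nilpotents, the
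ring of $SL_2(\ZZ)$-invariant $2$-class functions.
\end{abstract}

\maketitle
\pagestyle{plain}

\section{Introduction}

The character theory of a finite group $G$ rests on the isomorphism
\begin{equation}\label{classical-Eqn}
  R(G)\otimes\CC\cong\Cl(G;\CC)
\end{equation}
between its representation ring and its class functions. The purpose of this
paper is to prove a counterpart of \eqref{classical-Eqn} for higher
representations.

\vskip .3cm

We recall how the problem arose. Hopkins, Kuhn and Ravenel \cite{HKR} described
the Morava $E$-theory of $BG$ at height $n$ by class functions on commuting
$n$-tuples. These functions behave like characters, but no representations
enter their construction. Ganter and Kapranov \cite{GK} proposed that for $n=2$
the representations should be actions of $G$ on linear categories. They attached
a $2$-character to such an action and showed that it obeys the induction formula
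of \cite{HKR}. They expected higher categories to give longer tuples, and they
asked for an equivariant form of the $2$-vector bundle $K$-theory of
\cite{BDR}.

Taking $K$-theory turns a $2$-vector space into a module over the complex
$K$-theory spectrum $KU$. One is therefore led to actions of $G$ on
$KU$-modules, studied by Treumann \cite{Treumann}, and at higher levels to
actions on modules over Morava $E$-theory. Fix a prime $p$ and an integer
$n\geq1$, let $E$ be the Morava $E$-theory of height $n$ over
$\overline\FF_p$, and put
$$
  R_E(G)=K_0\bigl(\on{Fun}(BG,\Perf(E))\bigr).
$$
Clausen, Mathew, Naumann and Noel \cite[\S1]{CMNN} pose the problem of computing
such rings and note that very few examples are known. They expect a class over
$KU$ to be determined by a $2$-character, and they expect analogs at all
heights.

\vskip .3cm

Let $\LL=\ZZ_p^n\times\widehat\ZZ$. By a {\em tuple} in $G$ we mean a continuous
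homomorphism $a:\LL\to G$. This is a list $(g_1,\dots,g_n;h)$ of commuting
elements in which the $g_i$ have $p$-power order. We write $\Cl_{n+1}(G;R)$ for
the ring of conjugation invariant functions on tuples with values in a ring $R$.
Every $\xi\in R_E(G)$ has a character $\chi_\xi$ in such a ring. One takes the
trace of $h$, which lies in the $E$-cohomology of the centralizer of $h$, and
evaluates it at $(g_1,\dots,g_n)$ as in \cite{HKR}; see Definition
\ref{char-Def}.

Since $\LL=\ZZ_p^{n+1}\times\prod_{\ell\neq p}\ZZ_\ell$, there is a determinant
$\det:\Aut(\LL)\to\widehat\ZZ^\times$ with kernel $SL_{n+1}(\ZZ_p)$. For
$d\in\widehat\ZZ^\times$, let $\sigma_d$ be the Galois automorphism which raises
each root of unity to the power $d$. Here is our main result.

\begin{Thm}\label{main-Thm}
Let $G$ be a finite group and $\xi\in R_E(G)$.
\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
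\item The values of $\chi_\xi$ are cyclotomic integers, and
$\chi_\xi(a\gamma)=\sigma_{\det\gamma}(\chi_\xi(a))$ for all
$\gamma\in\Aut(\LL)$.
\item We have $\chi_\xi=0$ if and only if $\xi$ is nilpotent.
\item The quotient of $R_E(G)$ by its nilradical is free abelian of finite rank,
and $\chi$ induces an isomorphism
$$
  \bigl(R_E(G)/\on{nil}\bigr)\otimes\CC\;\cong\;
  \Cl_{n+1}(G;\CC)^{SL_{n+1}(\ZZ_p)}.
$$
This space is spanned by the characters induced from invertible representations
of abelian subgroups.
\item For $H\subseteq G$ and $\eta\in R_E(H)$ we have
$$
  \chi_{\on{ind}\eta}(a)=\frac1{|H|}
  \sum_{s\in G,\ s\inv as\subseteq H}\chi_\eta(s\inv as).
$$
For two representations $V,W$ of $G$, the Euler characteristic of the $E$-module
$\Hom_G(V,W)$ is $\frac1{|G|}\sum_a\overline{\chi_V(a)}\chi_W(a)$.
\end{enumerate}
\end{Thm}

The symmetry in (a) is not visible in the definition, where $h$ and the $g_i$
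play quite different roles. For a $p$-group, the tuples are those on which the
characters of \cite{HKR} at height $n+1$ are defined. Part (c) thus says exactly
which of the class functions of that theory are accounted for by
representations.

At height one we also obtain a statement which involves no choice of prime. Let
$2K(G)$ be the Grothendieck ring of compact modules over the equivariant
$K$-theory spectrum $KU_G$. It is a natural candidate for the value on $BG$ of
the theory asked for in \cite[\S8.1]{GK}.

\begin{Thm}\label{KU-Thm}
The $2$-character identifies $2K(G)\otimes\CC$, modulo its nilradical, with the
ring of $SL_2(\ZZ)$-invariant class functions on commuting pairs in $G$. This
ring is spanned by the Ganter--Kapranov $2$-characters of the actions of $G$ on
$2$-vector spaces.
\end{Thm}

\vskip .3cm

The proof is a form of Galois theory. We show that $R_E(G)\otimes\QQ$,
nilpotents included, is the ring of $\Aut(\LL)$-equivariant class functions with
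values in a ring $S$ which depends only on a multiple of the exponent of $G$
(Theorem \ref{universal-Thm}). The trivial group then shows that $\Aut(\LL)$
permutes the geometric points of $S$ transitively. It remains to find the
stabilizer of a point. We read it off from the case of cyclic $p$-groups, for
which we prove that $R_E(G)$ is the Burnside ring (Theorem \ref{cyclic-Thm}).

The first step needs an Artin induction theorem for $R_E(G)$. Such a theorem is
proved in \cite{CMNN} for $KU$ and for $p=2$, and is conjectured there for odd
$p$. Section \ref{induced-Sec} contains a proof for all $p$. Induction reduces
questions about $R_E(G)$ to abelian groups of bounded rank. The content of
Theorem \ref{main-Thm} is the computation of the ring.

\vskip .3cm

Several earlier works are close to ours. Mathew's appendix to \cite{Treumann}
shows that permutation modules generate the representations of $C_p$ over
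$p$-adic $K$-theory. Traces of local systems and their behavior under induction
are treated in general in \cite{CCRY}. Keidar and Ragimov \cite{KR} compare
iterated traces with the characters of \cite{HKR} for a class of representations
of symmetric groups. Ragimov \cite{Ragimov} computes the rationalized
$K(n)$-local cohomotopy of $BG$ in terms of $GL_n(\ZZ_p)$-orbits of $n$-tuples.
Modular invariance of secondary traces of dualizable categories goes back to
Ben-Zvi and Nadler \cite{BN}; for a recent account of $2$-characters see
\cite{PW}. That invariance does not apply here, as our modules are not assumed
to come from categories. We know of no earlier determination of
$R_E(G)/\on{nil}$ for a non-cyclic $p$-group. Techniques taken from other
sources are credited where they are used.

We do not prove that the nilradical of $R_E(G)\otimes\QQ$ is always zero. We
prove this when all abelian $p$-subgroups of $G$ are cyclic (Corollary
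\ref{exact-Cor}), and we return to the general case in Section
\ref{questions-Sec}.

\section{Background on representations over ring spectra}

\subsection{The representation ring}
All groups are finite unless we say otherwise. For an $\mathbb E_\infty$-ring
$B$ we put
$$
  \Rep_B(G)=\on{Fun}(BG,\Perf(B)),\qquad R_B(G)=K_0(\Rep_B(G)).
$$
The stable $\infty$-category $\Rep_B(G)$ is symmetric monoidal, and all its
objects are dualizable. The unit $\one$ has endomorphism ring $B^{hG}$. A
homomorphism $f:H\to G$ gives a symmetric monoidal functor $f^*$. We write
$K_0(B[G])$ for the Grothendieck group of perfect modules over the group ring.
It is an $R_B(G)$-module. A subscript $\QQ$ denotes rationalization.

We use two facts about $K_0$. If $B$ is a connective associative ring spectrum,
then $K_0(B)=K_0(\pi_0B)$. If $\mathcal I\subseteq\mathcal C$ is a thick
subcategory and $\mathcal C/\mathcal I\to\mathcal D$ is a fully faithful exact
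functor with dense image, then
\begin{equation}\label{K0-Eqn}
  K_0(\mathcal I)\longrightarrow K_0(\mathcal C)\longrightarrow K_0(\mathcal D)
\end{equation}
is exact in the middle \cite{Thomason}.

\subsection{Morava $E$-theory}
Put $k=\overline\FF_p$. We have $\pi_*E=E_0[\beta^{\pm1}]$, where $|\beta|=2$
and $E_0=W(k)[[u_1,\dots,u_{n-1}]]$. Let $e=\tau_{\geq0}E$. We choose a complex
orientation $x\in e^2(\CC P^\infty)$ such that, in the coordinate $y=\beta x$,
the $p$-series of the formal group $\mathbb G$ is
\begin{equation}\label{pseries-Eqn}
  [p](y)=py+_{\mathbb G}u_1y^p+_{\mathbb G}\dots+_{\mathbb G}
  u_{n-1}y^{p^{n-1}}+_{\mathbb G}y^{p^n}.
\end{equation}
Write $[p](y)=y\langle p\rangle(y)$. By Weierstrass preparation,
$\langle p\rangle(y)$ is a unit times a monic polynomial $Q(y)$ of degree
$p^n-1$, and $Q(0)$ is a unit times $p$. The Euler class of a linear character
$\lambda$ is denoted $x_\lambda$.

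If $Z$ is abelian of order prime to $p$, then $E[Z]$ splits according to the
characters of $Z$. Hence
\begin{equation}\label{coprime-Eqn}
  R_E(G\times Z)=R_E(G)\otimes R(Z).
\end{equation}

\begin{Lem}\label{push-Lem}
For every $f:H\to G$, the functor $f^*:\Rep_E(G)\to\Rep_E(H)$ has a left adjoint
$f_!$. These functors satisfy the projection formula, and they satisfy base
change for homotopy pullbacks of classifying spaces.
\end{Lem}

\begin{Pf}{}
All this holds for local systems of $K(n)$-local $E$-modules. So we only need to
see that $V_{hH}$, formed $K(n)$-locally, is perfect when $V$ is. The norm map
from orbits to fixed points is a $K(n)$-local equivalence \cite{HS}. Hence the
functor $\Hom(V_{hH},-)=(V^\vee\otimes-)^{hH}$ preserves colimits, and $V_{hH}$
is dualizable. Dualizable $K(n)$-local $E$-modules are perfect
\cite[Prop.~10.11]{Mathew}.
\end{Pf}

For an inclusion, $f_!$ is induction. For $f:G\to1$ we write $\int_G\xi$ for
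$f_!\xi\in K_0(E)=\ZZ$. For example, $\int_{C_p}1=p^n$.

\subsection{Reminder on Burnside rings}
The rational Burnside ring $A(G)_\QQ$ is the ring of functions on conjugacy
classes of subgroups. A $G$-set $X$ corresponds to its {\em marks}
$K\mapsto|X^K|$. Permutation modules give a ring map $A(G)\to R_B(G)$, which
commutes with pullback and induction.

Let $\eps_G\in A(G)_\QQ$ be the idempotent with mark $1$ at $G$ and $0$ at all
proper subgroups. It annihilates everything induced from a proper subgroup. For
$f:H\to G$, the element $f^*\eps_G$ has mark $1$ at the subgroups which map onto
$G$, and $0$ at the others. For $K\subseteq G$, the marks of
$\on{ind}_K^G\eps_K$ are nonzero exactly at the conjugates of $K$.

\begin{Def}
The group $G$ is {\em negligible for $B$} if $\eps_G=0$ in $R_B(G)_\QQ$.
\end{Def}

The description of marks above gives the following.

\begin{Lem}\label{negligible-Lem}
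(a) If $G$ is negligible for $B$, then every group which maps onto $G$ is
negligible for every $B$-algebra.

(b) Two elements of $A(G)_\QQ$ have the same image in $R_B(G)_\QQ$ if their
marks agree at all subgroups which are not negligible for $B$.
\end{Lem}

\section{The character of a representation}

\subsection{The main definition}
For a power $q$ of $p$, let $D_q$ be the quotient of
$$
  E^0(B(\ZZ/q)^n)=E_0[[y_1,\dots,y_n]]/([q](y_1),\dots,[q](y_n))
$$
which classifies level $q$ structures on $\mathbb G$. For $q>1$ it is a regular
local ring with parameters $y_1,\dots,y_n$, and it is finite and flat over $E_0$
\cite[Prop.~4.3]{Drinfeld}. Fix a homomorphism from $\varinjlim D_q$ to an
algebraically closed field $F$ of characteristic zero. We identify the algebraic
numbers in $F$ with those in $\CC$. As in \cite{HKR}, each $g:\ZZ_p^n\to G$ now
gives a ring homomorphism $\ev_g:E^0(BG)\to F$, naturally in $G$.

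\begin{Def}\label{char-Def}
Let $V\in\Rep_E(G)$ and $h\in G$. Then $h$ is an automorphism of the restriction
of $V$ to the centralizer $C_G(h)$, so it has a trace
$\tr(h|V)\in E^0(BC_G(h))$. The {\em character} of $V$ is
$$
  \chi_V(g;h)=\ev_g\tr(h|V),\qquad g=(g_1,\dots,g_n).
$$
\end{Def}

Traces are multiplicative, and they are additive in cofiber sequences
\cite{CCRY}. We therefore obtain a ring homomorphism
$\chi:R_E(G)\to\Cl_{n+1}(G;F)$, and $\chi_{f^*\xi}(a)=\chi_\xi(fa)$.

\subsection{Examples of characters}

\begin{Exa}[Permutation modules]\label{perm-Exa}
For a finite $G$-set $X$, the trace of $h$ on $E[X]$ is the image of the class
of $X^h$ in the Burnside ring of $C_G(h)$. By \cite[Thm.~D]{HKR},
$\chi_{E[X]}(a)$ is the number of points fixed by $a$. So the character of an
element of $A(G)_\QQ$ at $a$ is its mark at the image of $a$.
\end{Exa}

The next example generalizes the one-dimensional $2$-representations of
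\cite[\S5.1]{GK}. A tuple in $\LL/N\LL$ is the same as an endomorphism of this
group, so it has a determinant in $\ZZ/N$.

\begin{Prop}\label{line-Prop}
For every $N\geq1$ there are an invertible object $L\in\Rep_E(\LL/N\LL)$ and a
primitive $N$th root of unity $\zeta\in F$ such that
$\chi_L(a)=\zeta^{\det a}$.
\end{Prop}

\begin{Pf}{}
If $N$ is prime to $p$, take a faithful character of $\ZZ/N$ in
\eqref{coprime-Eqn}. By taking tensor products, we are left with the case where
$N=q$ is a power of $p$.

Let $K=K(\ZZ/q,n)$. Hopkins and Lurie \cite[Thms.~3.4.1 and 3.5.1]{HL} show that
$L_{K(n)}E[K]$ is even, and that the spectrum of its $\pi_0$ is the group scheme
of alternating $n$-linear maps $\mathbb G[q]^n\to\mathbb G_m$. The
identification is by pullback along the cup product $(B\ZZ/q)^n\to K$. This
group scheme is finite \'etale, with geometric fibers cyclic of order $q$. Since
$k$ is algebraically closed, it has a generator over $E_0$. By \'etaleness the
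generator comes from a map of $\mathbb E_\infty$-rings, hence from an infinite
loop map $\omega:K\to GL_1(E)$. Let $t_0,\dots,t_n$ be the coordinate classes in
$H^1((\ZZ/q)^{n+1};\ZZ/q)$, and let $L$ be classified by
$$
  B(\ZZ/q)^{n+1}\xrightarrow{\ t_0\cdots t_n\ }K(\ZZ/q,n+1)
  \xrightarrow{\ B\omega\ }BGL_1(E).
$$

A tuple $(g;h)$ gives a map $B(\ZZ/q)^n\times S^1\to B(\ZZ/q)^{n+1}$. The trace
of $h$ on $g^*L$ is the monodromy along $S^1$. It is obtained by applying
$\omega$ to the slant product of $t_0\cdots t_n$ with $[S^1]$, which is
$$
  \pm\sum_i(-1)^it_i(h)\prod_{l\neq i}g^*t_l.
$$
In $F$, the element $\omega(\prod_{l\neq i}g^*t_l)$ becomes the value of an
alternating form of order $q$ on the $n$ vectors $g^*t_l$ of
$\mathbb G[q](F)\cong(\ZZ/q)^n$. This value is a fixed primitive $q$th root of
unity raised to the corresponding minor of $a$. Expanding $\det a$ along the
column of $h$ gives the result.
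\end{Pf}

\section{Induced representations}\label{induced-Sec}

This section proves the form of Artin's induction theorem that we need.

\begin{Thm}[{compare \cite[Thm.~E]{CMNN}}]\label{Artin-Thm}
A finite group which is not a quotient of $\LL$ is negligible for $E$.
\end{Thm}

\subsection{Reduction to large rank}

\begin{Lem}\label{large-Lem}
Theorem \ref{Artin-Thm} holds if $C_p^r$ is negligible for $E$ for some $r$.
\end{Lem}

\begin{Pf}{}
A group which is not a quotient of $\LL$ is nonabelian, or maps onto $C_\ell^2$
for a prime $\ell\neq p$, or maps onto $C_p^{n+2}$.

For nonabelian $G$ we argue as in \cite{CMNN}. Let $U$ be an irreducible complex
representation of dimension $d>1$. By the projective bundle theorem,
$E^{\mathbb P(U)}\simeq\one^{\oplus d}$ in $\Rep_E(G)$. Since $\mathbb P(U)$ is
a finite $G$-complex without fixed points, we get $d\eps_G=0$. The group
$C_\ell^2$ is negligible by \eqref{coprime-Eqn}.

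For the last case we push idempotents along quotient maps, in the manner of
\cite{Bouc}. Let $A=C_p^r$ and let $f:A\times C_p\to A$ be the projection. A
comparison of marks gives
$$
  f^*\eps_A=\eps_{A\times C_p}+\frac1p\sum_\iota\iota_!\eps_A,
$$
where $\iota$ runs over the $p^r$ sections of $f$. Applying $f_!$, we obtain
$$
  (p^n-p^{r-1})\,\eps_A=f_!\,\eps_{A\times C_p}\quad\text{in }R_E(A)_\QQ.
$$
So if $r\geq n+2$ and $C_p^{r+1}$ is negligible, then $C_p^r$ is negligible.
Descending induction finishes the proof.
\end{Pf}

\subsection{Geometric fixed points}
Let $B$ be an $\mathbb E_\infty$-algebra over $e$. For an elementary abelian
$p$-group $H$, put
$$
  \Delta_H=\prod_{\lambda\neq0}x_\lambda,\qquad \Phi^HB=B^{hH}[\Delta_H\inv],
$$
where $\lambda$ runs over the nontrivial characters of $H$. Thus $\Phi^1B=B$ and
$\Phi^{C_p}B=B^{tC_p}$. A surjection $H\to H'$ gives a ring map
$\Phi^{H'}B\to\Phi^HB$.

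\begin{Lem}\label{strata-Lem}
Let $A$ be an elementary abelian $p$-group. Suppose that $\eps_{A/H}$
annihilates $K_0((\Phi^HB)[A/H])_\QQ$ for every $H\subseteq A$. Then $A$ is
negligible for $B$.
\end{Lem}

\begin{Pf}{}
List the subgroups $H_1,H_2,\dots$ of $A$ by increasing order. Let
$\mathcal P_i\subseteq\Rep_B(A)$ be the thick subcategory generated by the
$B[A/H_j]$ with $j\leq i$. It is stable under tensoring with finite $A$-sets. We
show by induction that $\eps_A$ annihilates $K_0(\mathcal P_i)_\QQ$. This
suffices, since the last $\mathcal P_i$ contains $\one$.

Put $H=H_i$, and let $\Delta$ be the product of the Euler classes of those
characters of $A$ which are nontrivial on $H$. It restricts to zero on every
subgroup not containing $H$, so it is nilpotent on each object of
$\mathcal P_{i-1}$. Its cone is built from the cells of a representation sphere
without $H$-fixed points, so tensoring with the cone takes $\mathcal P_i$ into
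$\mathcal P_{i-1}$. It follows that mapping spectra in
$\mathcal P_i/\mathcal P_{i-1}$ are obtained by inverting $\Delta$. In
particular, the mapping spectrum from $B[A/H]$ to $V$ is
$$
  \Psi(V)=V^{hH}[\Delta_H\inv].
$$

After choosing a complement to $H$, we may view $\Psi(V)$ as a module over
$(\Phi^HB)[A/H]$. The functor $\Psi$ takes the generator $B[A/H]$ to the free
module of rank one. So it embeds $\mathcal P_i/\mathcal P_{i-1}$ densely in the
perfect modules. It turns tensoring with an $A$-set $X$ into tensoring with
$X^H$, and so it turns $\eps_A$ into $\eps_{A/H}$. Since $\eps_A$ is idempotent,
the inductive step follows from \eqref{K0-Eqn}.
\end{Pf}

The object $X$ in the next proof is modeled on Voevodsky's construction of the
Rost motive \cite{Voevodsky}.

\begin{Lem}\label{top-Lem}
If $H$ has rank at least $n+2$, then $p=0$ in $K_0(\Phi^He)$.
\end{Lem}

\begin{Pf}{}
We may assume that $H=C_p^{n+2}$. Let $g_0,\dots,g_{n+1}$ be its standard
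generators, and let $x_0,\dots,x_{n+1}$ be the Euler classes of the coordinate
characters.

\vskip .2cm
\noindent{\em Step 1: an odd class.} Put $v_0=p$ and $v_j=u_j\beta^{p^j-1}$ for
$1\leq j\leq n$, with $u_n=1$. By \eqref{pseries-Eqn} there are homogeneous
series $m_j\in e_*[[x]]$ with
$$
  x\langle p\rangle(\beta x)=\sum_{j=0}^nv_jm_j(x),\qquad
  m_j(x)\equiv x^{p^j}\mod(p,\beta).
$$
Let $c_i=(-1)^i\det(m_j(x_l))_{0\leq j\leq n,\ l\neq i}$. It has cohomological
degree $2m$, where $m=1+p+\dots+p^n$. With
$r_i=x_i\langle p\rangle(\beta x_i)$ we have $\sum_ic_ir_i=0$.

Let $\TT$ be the circle group and $\mathcal O=e^{h\TT^{n+2}}$. By the Gysin
sequence, $e^{hH}$ is the tensor product over $\mathcal O$ of the cofibers
$\mathcal O/r_i$. So it receives a map from the cofiber of
$(r_i):\bigoplus_i\Sigma^{-2}\mathcal O\to\mathcal O$. The relation
$\sum c_ir_i=0$ defines an odd homotopy class of this cofiber, and hence a class
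$\delta\in e^{2m+1}(BH)$. Its image in $H^*(H;E_0/p)$ is
$$
  \bar\delta=\pm\sum_i(-1)^ia_i\det\bigl(x_l^{p^j}\bigr)_{0\leq j\leq n,\ l\neq i},
$$
where the $a_i\in H^1(H;\FF_p)$ are the coordinate classes.

\vskip .2cm
\noindent{\em Step 2: a module of class $p$.} Let $M\in\Rep_e(H)$ be the fiber
of $\delta:\Sigma^{-2m}\one\to\Sigma\one$. Let $X=\on{Sym}^{p-1}M$, which is a
summand of $M^{\otimes(p-1)}$ because $(p-1)!$ is invertible. The filtration
$\one\to M$ induces a filtration $X_0\to\dots\to X_{p-1}=X$ with
$X_j/X_{j-1}=\Sigma^{-2mj}\one$. By the Leibniz rule, the connecting map from
the $j$th quotient to the $(j-1)$st is $\pm j\delta$. So
$Y=X^{hH}[\Delta_H\inv]$ is a perfect $\Phi^He$-module whose class is $p$. We
shall show that $Y=0$.

In $\pi_0\Phi^He$ the polynomial $Q(\beta x_0t)$, of degree less than $p^n$, has
the roots $t=x_\lambda/x_0$ for $\lambda\neq0$. There are more than $p^n$ of
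these, and their differences are units, since $x_\lambda-x_\mu$ is a unit
multiple of $x_{\lambda-\mu}$. So the polynomial is zero. Hence $p=0$ and
$\beta$ is nilpotent in $\pi_*\Phi^He$, and it suffices to prove
$Y/(\beta,p)=0$. Now $X/(\beta,p)$ is obtained by extension of scalars from the
object $\bar X\in D^b(k[H])$ built in the same way from $\bar\delta$. So it
suffices to show that $\Delta_H$ is nilpotent on $\bar X$.

\vskip .2cm
\noindent{\em Step 3: supports.} For $0\neq\alpha\in k^{n+2}$ consider the map
$k[t]/t^p\to k[H]$ which sends $t$ to $\sum\alpha_i(g_i-1)$. On cohomology it
sends $a_i$ to $\alpha_ia$ and $x_i$ to $\alpha_i^px$, where $a$ and $x$ are the
generators in degrees $1$ and $2$. By the theorem of Avrunin and Scott, the
point $(\alpha_i^p)$ lies in the support of $\bar X$ if and only if the
restriction of $\bar X$ is nonzero in the stable module category of $k[t]/t^p$.
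See \cite[\S5.8]{Benson} for both facts.

Suppose that $\Delta_H$ is nonzero at this point. Then the $\alpha_i$ are
linearly independent over $\FF_p$. The class $\bar\delta$ restricts to
$\pm\det(\alpha_i^{p^j})_{0\leq i,j\leq n+1}\,ax^m$, and this Moore determinant
is nonzero. In the stable module category we have $\Sigma^2k\cong k$. So
$\bar X_0=k$ there, and $\bar X_j$ is a nonsplit extension of $k$ by
$\bar X_{j-1}$ for $1\leq j\leq p-1$. By induction
$\bar X_j\cong k[t]/t^{j+1}$, and $\bar X$ is stably zero. Thus $\Delta_H$
vanishes on the support of $\bar X$, as required.
\end{Pf}

\subsection{Iterating the Tate construction}
Define connective $e$-algebras by $e_0=e$ and
$e_{j+1}=\tau_{\geq0}(e_j^{tC_p})$, with the trivial action of $C_p$ each time.

\begin{Lem}\label{stop-Lem}
For $d=p^n$, the group $C_p$ is negligible for $e_d$.
\end{Lem}

\begin{Pf}{}
Put $w_0=\beta$. For $j\geq1$ let $w_j\in\pi_2e_j$ be the inverse of the Euler
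class in $e_{j-1}^{tC_p}$, and let $z_j=w_{j-1}/w_j\in\pi_0e_j$. Then
$\beta/w_j=z_1\cdots z_j$, and so $Q(z_1\cdots z_j)=0$. For
$b\in\pi_0e_{j-1}$, the element $1-bz_j$ is a unit, since it comes from a power
series in the Euler class with constant term $1$.

For $1\leq i\leq d$ we construct a polynomial $Q_i$ over $\pi_0e_d$, of degree
at most $d-i$ and with constant term $Q(0)$, which vanishes at
$$
  1,\quad z_{i+1},\quad z_{i+1}z_{i+2},\quad\dots,\quad z_{i+1}\cdots z_d.
$$
Start with $Q_1(t)=Q(z_1t)$. Given $Q_i$, write $Q_i(t)=(1-t)Q'(t)$ and put
$Q_{i+1}(t)=Q'(z_{i+1}t)$. This has the required roots because $1-t$ is a unit
at each listed root of $Q_i$ after the first. The polynomial $Q_d$ is constant
and has a root. So $Q(0)=0$, that is, $p=0$ in $\pi_0e_d$.

By the Hopkins--Mahowald theorem \cite[Thm.~4.18]{MNN}, there is now an
$\mathbb E_2$-map $H\FF_p\to e_d$. The module $\FF_p[C_p]$ is an iterated
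extension of $p$ trivial modules, so the same holds for $e_d[C_p]$. Therefore
$\eps_{C_p}=1-[C_p]/p$ vanishes.
\end{Pf}

\begin{Pf}{ of Theorem \ref{Artin-Thm}}
Suppose that $C_p^r$ is negligible for $e_{j+1}$, with $r\geq1$. We claim that
$A=C_p^{r+n+1}$ is negligible for $e_j$. We check the hypothesis of Lemma
\ref{strata-Lem} for each $H\subseteq A$.

For $H=1$, the group $K_0(e_j[A])=K_0((\pi_0e_j)[A])$ is a module over the
Grothendieck ring of $\ZZ[A]$-lattices. Since $A$ is not cyclic, $\eps_A$ is
rationally zero in that ring, by Swan's induction theorem \cite{Swan}. If $H$
has rank between $1$ and $n+1$, then $\Phi^He_j$ is an $e_{j+1}$-algebra and
$A/H$ has rank at least $r$. So $A/H$ is negligible for $\Phi^He_j$. If $H$ has
larger rank, then $K_0((\Phi^He_j)[A/H])_\QQ=0$ by Lemma \ref{top-Lem}. This
proves the claim.

Starting from Lemma \ref{stop-Lem}, we find that some $C_p^r$ is negligible for
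$e$, and hence for $E$. Now apply Lemma \ref{large-Lem}.
\end{Pf}

\section{Representations of cyclic groups}

\subsection{The representation ring of a cyclic group}

\begin{Thm}\label{cyclic-Thm}
Let $C$ be a cyclic $p$-group. The permutation modules generate $\Rep_E(C)$ as a
thick subcategory, and $A(C)\to R_E(C)$ is an isomorphism.
\end{Thm}

We again alternate Tate constructions with connective covers, but now we keep
the residual action of the circle. Let $P_0=E$ with the trivial action of $\TT$,
and put
$$
  B_j=\tau_{\geq0}P_j,\qquad P_{j+1}=B_j^{tC_p},
$$
where $\TT$ acts on $P_{j+1}$ through $\TT\cong\TT/C_p$. These are
$\mathbb E_\infty$-algebras over $e$ with an action of $\TT$. We use two
consequences of the Tate orbit lemma of Nikolaus and Scholze
\cite[Lemmas II.4.1 and II.4.2]{NS}. For a bounded below spectrum $X$ with an
action of $C\neq1$, respectively of $\TT$, the canonical maps
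\begin{equation}\label{NS-Eqn}
  X^{tC}\to(X^{tC_p})^{hC/C_p},\qquad X^{t\TT}\to(X^{tC_p})^{h\TT/C_p}
\end{equation}
are an equivalence, respectively a $p$-completion.

Let $O=E_0[[y]]$, $f_0=y$ and $f_{j+1}=\langle p\rangle([p^j](y))$. As
$f_{j+1}\equiv p$ modulo $y$, each $O/f_j$ is a regular local ring with residue
field $k$.

\begin{Lem}\label{tower-Lem}
There are an isomorphism $\pi_0B_j^{h\TT}\cong O$ and a class
$u\in\pi_2B_j^{h\TT}$ such that $ux=f_j$, $\beta x=[p^j](y)$ and
$\pi_*P_j=(O/f_j)[u^{\pm1}]$.
\end{Lem}

\begin{Pf}{}
For $j=0$ take $u=\beta$. Assume the statement for $j$. As
$B_j=B_j^{h\TT}/x$ is even and connective, we have
$\pi_*B_j^{t\TT}=O[x^{\pm1}]$. The standard character of $\TT/C_p$ has Euler
class $x'=x\langle p\rangle(\beta x)=xf_{j+1}$, and the Gysin sequence gives
$P_{j+1}=B_j^{t\TT}/x'$. So $\pi_*P_{j+1}=(O/f_{j+1})[x^{\pm1}]$. Since $O$ is
$p$-complete, \eqref{NS-Eqn} gives $P_{j+1}^{h\TT}=B_j^{t\TT}$. The map
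$B_{j+1}^{h\TT}\to P_{j+1}^{h\TT}$ is an isomorphism on homotopy in degrees
$\geq0$. Take $x\inv$ as the new class $u$. Then $ux'=f_{j+1}$ and
$\beta x'=[p^{j+1}](y)$.
\end{Pf}

For a finite $p$-group $C\subset\TT$ and $B$ one of these rings, $\Perf(B)^{hC}$
is the category of perfect $B$-modules with a semilinear action of $C$. Call
$(B,C)$ {\em good} if the objects $B[C/C']$, for $C'\subseteq C$, generate this
category as a thick subcategory, and their classes generate its $K_0$.

\begin{Prop}\label{good-Prop}
All pairs $(B_j,C)$ and $(P_j,C)$ are good.
\end{Prop}

\begin{Pf}{}
If $M\in\Perf(P_j)^{hC}$, then $\tau_{\geq0}M$ has finitely generated homotopy
over the regular ring $(O/f_j)[u]$. So it lies in $\Perf(B_j)^{hC}$, and
inverting $u$ recovers $M$. Hence $(P_j,C)$ is good if $(B_j,C)$ is.

We use induction on $|C|$, for all $j$ at once. The case $C=1$ holds because
$\pi_0B_j$ is local. Let $C\neq1$. Write $B=B_j$ and $P=P_{j+1}$, and consider
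the lax symmetric monoidal functor $tM=M^{tC_p}$ on $\Perf(B)^{hC}$.

We first show that $tM$ is perfect over $P$. The maps $M\to M/u^i$ are
increasingly connected, so $tM=\varprojlim t(M/u^i)$. On $P$, the class $u$ is a
unit multiple of $f_j$. So $tM$ is derived $f_j$-complete. Its quotient by $f_j$
is the Tate cohomology of $M/u$, which has finitely many nonzero homotopy groups,
each finitely generated over $O$. By Nakayama's lemma, the homotopy groups of
$tM$ are finitely generated. Since $\pi_0P$ is regular, $tM$ is perfect.

Next we show that the cone $Z$ of $tM\otimes_PtM'\to t(M\otimes_BM')$ is zero.
Choose $b_1,\dots,b_n\in O$ lifting regular parameters of $O/f_j$. Then
$B/(u,b_1,\dots,b_n)$ is the $B$-algebra $Hk$ with trivial action. So
$Z/(f_j,b_1,\dots,b_n)$ is the analogous cone for two objects of
$D^b(k[C_p])$. That cone vanishes, because the unit generates $D^b(k[C_p])$.
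Since $Z$ is perfect, Nakayama's lemma gives $Z=0$.

Let $\mathcal I$ be the thick subcategory generated by $B[C]$. In the quotient
$\Perf(B)^{hC}/\mathcal I$, the mapping spectrum from $M$ to $M'$ is
$(M^\vee\otimes_BM')^{tC}$. This follows from \cite[Thm.~I.3.3]{NS} on writing
$M^\vee\otimes_BM'$ as a filtered colimit of objects of $\mathcal I$. By
\eqref{NS-Eqn} and the monoidality of $t$, the functor
$$
  t:\Perf(B)^{hC}/\mathcal I\longrightarrow\Perf(P)^{hC/C_p}
$$
is fully faithful. It sends $B[C/C']$ to $P[C/C']$ for $C'\neq1$. By induction
$(P,C/C_p)$ is good, so the image is dense, and these objects generate both the
target and its $K_0$. Finally, the endomorphism ring of $B[C]$ is connective,
and its $\pi_0$ is the local ring $(O/f_j)[C]$. So $K_0(\mathcal I)$ is
generated by the class of $B[C]$. By \eqref{K0-Eqn}, the pair $(B,C)$ is good.
\end{Pf}

\begin{Pf}{ of Theorem \ref{cyclic-Thm}}
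Apply the proposition to $P_0=E$. The map $A(C)\to R_E(C)$ is injective by
Example \ref{perm-Exa}.
\end{Pf}

\subsection{A first symmetry of characters}

\begin{Prop}\label{twist-Prop}
For all $V\in\Rep_E(G)$ and $1\leq i\leq n$ we have
$\chi_V(g;hg_i)=\chi_V(g;h)$.
\end{Prop}

\begin{Pf}{}
We treat $i=1$, the other cases being the same. By naturality we may assume that
$G=C\times G'\times\langle h\rangle$, where $C=\ZZ/q$ is generated by $g_1$,
the group $G'=(\ZZ/q)^{n-1}$ has basis $g_2,\dots,g_n$, and $q>1$. Put
$\Lambda=E^0(B(C\times G'))$, and let $\tau\in\Lambda$ be the restriction of
$\tr(hg_1|V)-\tr(h|V)$. We must show that $\tau$ maps to zero in $D_q$.

The Euler class $\theta=[q/p](y_1)$ vanishes on the proper subgroups of $C$. Put
$E'=E^{hC}[\theta\inv]$. The lax symmetric monoidal functor
$W\mapsto W^{hC}[\theta\inv]$ kills everything induced from a proper subgroup.
By Theorem \ref{cyclic-Thm} it is therefore a symmetric monoidal functor
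$\Rep_E(C)\to\Perf(E')$. It induces a symmetric monoidal functor
$$
  \Rep_E(C\times G')\longrightarrow\Rep_{E'}(G').
$$
This functor sends the automorphism $g_1$ to the identity, since $C$ acts
trivially on $C$-fixed points. Hence $\tau$ maps to zero in $\pi_0(E')^{hG'}$.

Let $J=(y_2,\dots,y_n)$. Writing $BG'$ as a union of products of lens spaces,
we see that $(E')^{hG'}$ is the $J$-completion of
$E^{h(C\times G')}[\theta\inv]$. Since $\Lambda$ is Noetherian,
$\pi_0(E')^{hG'}$ is the $J$-adic completion of $\Lambda[\theta\inv]$. So the
image of $\tau$ in $D_q[\theta\inv]$ lies in every power of $J$.

The ring $D_q/J$ is a one-dimensional domain, and $\theta$ is nonzero in it.
Otherwise all $[q/p](y_i)$ would vanish there. These elements generate the
maximal ideal of $D_p$, over which $D_q$ is finite, so $D_q/J$ would be
Artinian. Thus $J$ is a proper ideal of the Noetherian domain $D_q[\theta\inv]$.
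Krull's intersection theorem shows that $\tau$ is zero in $D_q$.
\end{Pf}

\section{The character theorem}\label{theorem-Sec}

\subsection{The universal character}\label{universal-Sec}
Fix $N\geq1$. In this section the groups $G$ and $H$ have exponent dividing $N$.
Put
$$
  \Pi=\LL/N\LL,\qquad\Gamma=\Aut(\Pi),\qquad\eps=\eps_\Pi,\qquad
  S=\eps\,R_E(\Pi)_\QQ.
$$
Thus $S$ is a commutative ring with unit $\eps$ and with an action of $\Gamma$.
A tuple in $G$ is a homomorphism $\Pi\to G$. Evaluating characters at the
identity of $\Pi$ gives a unital homomorphism $\varphi:S\to F$, by Example
\ref{perm-Exa}. In particular $S\neq0$.

\begin{Def}
The {\em universal character} of $\xi\in R_E(G)_\QQ$ is the class function
$\uchi_\xi(a)=\eps\cdot a^*\xi\in S$.
\end{Def}

We have $\chi_\xi=\varphi\circ\uchi_\xi$. The universal character lies in the
ring $\Cl_{n+1}(G;S)^\Gamma$ of those class functions $\psi$ for which
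$\psi(a\gamma)=\gamma^*\psi(a)$ for all $\gamma\in\Gamma$.

\begin{Lem}\label{sections-Lem}
For $f:H\to\Pi$ we have
$$
  f^*\eps=\frac1{|\ker f|}\sum_\iota\iota_!\,\eps\quad\text{in }R_E(H)_\QQ,
$$
where $\iota$ runs over the homomorphisms $\Pi\to H$ with $f\iota=\id$.
\end{Lem}

\begin{Pf}{}
By Theorem \ref{Artin-Thm} and Lemma \ref{negligible-Lem}, it suffices to
compare marks at a subgroup $K\subseteq H$ which is a quotient of $\LL$, and
hence of $\Pi$. If $f(K)\neq\Pi$, both marks vanish. Otherwise $f$ maps $K$
isomorphically to $\Pi$, and the mark on the left is $1$. The mark of
$\iota_!\eps$ is the number of $s\in\ker f$ with $s\inv Ks=\iota(\Pi)$. For each
$s$ exactly one section has this image. So the mark on the right is $1$ as well.
\end{Pf}

\begin{Prop}\label{transfer-Prop}
For any homomorphism $f:H\to G$ and any $\eta\in R_E(H)_\QQ$,
$$
  \uchi_{f_!\eta}(a)=\frac1{|H|}\sum_{fb=s\inv as}\uchi_\eta(b).
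$$
The sum is over pairs consisting of a tuple $b$ in $H$ and an element $s\in G$.
\end{Prop}

\begin{Pf}{}
The right side is the sum of $\uchi_\eta$ over the groupoid of lifts of
$B\Pi\to BG$ to $BH$, each isomorphism class being weighted by the inverse order
of its automorphism group. By base change we may therefore replace $BG$ by
$B\Pi$, the tuple $a$ by the identity, and $BH$ by a component of
$B\Pi\times_{BG}BH$. The new group $H$ is a subgroup of the product of $\Pi$
with the old one, so its exponent still divides $N$. The formula now reads
$$
  \eps\cdot f_!\eta=\frac1{|\ker f|}\sum_\iota\eps\cdot\iota^*\eta.
$$
This follows on multiplying Lemma \ref{sections-Lem} by $\eta$ and applying
$f_!$.
\end{Pf}

\begin{Thm}[{compare \cite[Thm.~C]{HKR}}]\label{universal-Thm}
The universal character is a ring isomorphism
$$
  R_E(G)_\QQ\cong\Cl_{n+1}(G;S)^\Gamma.
$$
\end{Thm}

\begin{Pf}{}
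For $\eta\in S$ and an endomorphism $\gamma$ of $\Pi$, we have
$\uchi_\eta(\gamma)=\gamma^*\eta$ if $\gamma\in\Gamma$, and
$\uchi_\eta(\gamma)=0$ otherwise. Proposition \ref{transfer-Prop} for $\Pi\to1$
therefore gives $\int_\Pi\eps=|\Gamma|/|\Pi|$. We claim that the inverse of
$\uchi$ is
$$
  \psi\longmapsto\frac{|\Pi|}{|\Gamma|\,|G|}\sum_{a:\Pi\to G}a_!\,\psi(a).
$$

Apply Lemma \ref{sections-Lem} to the projection $\Pi\times G\to\Pi$. Multiply
by the pullback of $\xi\in R_E(G)_\QQ$ and push forward to $G$. The result is
$$
  \Bigl(\int_\Pi\eps\Bigr)\,\xi=\frac1{|G|}\sum_aa_!\,\uchi_\xi(a),
$$
which proves one half of the claim. For the other half, let $\psi$ be an
equivariant class function. By Proposition \ref{transfer-Prop}, the universal
character of $\sum_aa_!\psi(a)$ at a tuple $a'$ is
$$
  \frac1{|\Pi|}\sum_{a\gamma=s\inv a's}\gamma^*\psi(a).
$$
Here $\gamma\in\Gamma$ and $s\in G$ are arbitrary, and they determine $a$. Each
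term equals $\psi(a')$, so the total is $|\Gamma||G|\psi(a')/|\Pi|$.
\end{Pf}

\subsection{Modular invariance}
Recall that if a finite group acts on a commutative $\QQ$-algebra with invariant
ring $\QQ$, then it acts transitively on the homomorphisms from the algebra to
$F$. Taking $G=1$ in Theorem \ref{universal-Thm} gives $S^\Gamma=\QQ$. So $S$ is
integral over $\QQ$, and every homomorphism $S\to F$ has the form
$\varphi\gamma^*$.

\begin{Prop}\label{modular-Prop}
If $\gamma\in\Gamma$ has determinant $1$, then $\varphi\gamma^*=\varphi$.
\end{Prop}

\begin{Pf}{}
By \eqref{coprime-Eqn} we may assume that $N=q$ is a power of $p$. Then
$\Gamma=GL_{n+1}(\ZZ/q)$. Let $\Gamma_0$ be the stabilizer of $\varphi$. Let
$b:\Pi\to C=\ZZ/q$ be the last coordinate, and let $\Gamma_b$ be its stabilizer.

Every element of $S^{\Gamma_b}$ is the value at $b$ of an equivariant class
function on $C$. By Theorem \ref{universal-Thm} it has the form $\eps\,b^*\xi$
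with $\xi\in R_E(C)_\QQ$. By Theorem \ref{cyclic-Thm}, the class $\xi$ lies in
$A(C)_\QQ$, so $\eps\,b^*\xi$ is a rational multiple of $\eps$. Thus
$S^{\Gamma_b}=\QQ$. So $\Gamma_b$ is already transitive on $\Hom(S,F)$, which
means that $\Gamma=\Gamma_b\Gamma_0$. Equivalently, $\Gamma_0$ is transitive on
the surjections $\Pi\to C$.

By Proposition \ref{twist-Prop}, the group $\Gamma_0$ contains the transvections
$v\mapsto v+b(v)w$ for all $w\in\ker b$. By transitivity it contains the
corresponding transvections for every surjection in place of $b$. These include
the elementary matrices, which generate $SL_{n+1}(\ZZ/q)$.
\end{Pf}

\begin{Thm}\label{S-Thm}
The image of $\varphi$ is $\QQ(\mu_N)$, and its kernel consists of nilpotent
elements. For $\gamma\in\Gamma$ we have
$\varphi\gamma^*=\sigma_{\det\gamma}\varphi$.
\end{Thm}

\begin{Pf}{}
By Proposition \ref{modular-Prop}, the homomorphism $\varphi\gamma^*$ depends
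only on $\det\gamma$. It takes the value $\zeta^{\det\gamma}$ on the element
$\eps[L]$ given by Proposition \ref{line-Prop}. So a homomorphism $S\to F$ is
determined by its value on this element. If $\sigma$ is an automorphism of
$\overline\QQ$ with $\sigma\zeta=\zeta^{\det\gamma}$, it follows that
$\sigma\varphi=\varphi\gamma^*$. This proves the first and last assertions.

Now let $\varphi(\eta)=0$. Then $\varphi(\gamma^*\eta)=0$ for all $\gamma$. The
polynomial $\prod_{\gamma\in\Gamma}(t-\gamma^*\eta)$ has coefficients in
$S^\Gamma=\QQ$, so it equals its image $t^{|\Gamma|}$ under $\varphi$. Hence
$\eta^{|\Gamma|}=0$.
\end{Pf}

\subsection{Proof of the main theorem}
We need one integral fact. Its proof is a standard argument with power
operations, compare \cite[\S4]{CSY}.

\begin{Lem}\label{torsion-Lem}
Torsion elements of $R_E(G)$ are nilpotent.
\end{Lem}

\begin{Pf}{}
Let $\ell$ be a prime. For $V\in\Rep_E(G)$, let $\alpha(V)\in R_E(G)$ be the
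pushforward of $V^{\otimes\ell}$ along $G\times C_\ell\to G$. Consider a cofiber
sequence $V'\to V\to V''$ with $[V']=\xi$ and $[V'']=\eta$. The induced
filtration of $V^{\otimes\ell}$ gives
$$
  \alpha(V)=\alpha(V')+\alpha(V'')
  +\frac{(\xi+\eta)^\ell-\xi^\ell-\eta^\ell}{\ell}.
$$
The last term is an integral polynomial and a symmetric $2$-cocycle. So
$V\mapsto([V],\alpha(V))$ is additive with values in an abelian extension of
$R_E(G)$ by itself, and $\alpha$ descends to $R_E(G)$. It satisfies
$\alpha(m\xi)=m\alpha(\xi)+\frac{m^\ell-m}{\ell}\xi^\ell$. Suppose that
$m\xi=0$ and that $\ell$ divides $m$. Multiplying the last identity by $\xi$
gives $(m/\ell)\xi^{\ell+1}=0$. The lemma follows by induction on $m$.
\end{Pf}

\begin{Pf}{ of Theorem \ref{main-Thm}}
Take $N=|G|$. By Theorem \ref{S-Thm}, the values of $\chi_\xi$ lie in
$\QQ(\mu_N)$ and transform as stated in (a). Proposition \ref{transfer-Prop}
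gives the induction formula in (d). It also gives
$$
  \int_G\xi=\frac1{|G|}\sum_a\chi_\xi(a).
$$
Applying this to the powers of $\xi$, we see that all power sums of the numbers
$\chi_\xi(a)$ are integers. So for each prime $\ell$, the rational function
$\sum_a(1-\chi_\xi(a)t)\inv$ has no pole in the open $\ell$-adic unit disc. Thus
the $\chi_\xi(a)$ are algebraic integers, which completes (a). Next,
$$
  \chi_{V^\vee}(g;h)=\chi_V(g;h\inv)=\overline{\chi_V(g;h)},
$$
and $\Hom_G(V,W)$ has class $\int_G[V^\vee\otimes W]$ by the proof of Lemma
\ref{push-Lem}. This completes (d).

Taking $\Gamma$-invariants is exact over $\QQ$. So Theorems \ref{universal-Thm}
and \ref{S-Thm} show that
$$
  \chi:R_E(G)_\QQ\longrightarrow\Cl_{n+1}(G;\QQ(\mu_N))^\Gamma
$$
is surjective, and that its kernel consists of nilpotent elements. Together with
Lemma \ref{torsion-Lem}, this proves (b). By (a) and (b), the ring
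$R_E(G)/\on{nil}$ embeds in a finite product of copies of $\ZZ[\mu_N]$. By
Galois descent along $\QQ(\mu_N)/\QQ$, the complexification of the target above
is the space of class functions invariant under $\ker(\det)$. This gives the
isomorphism in (c).

It remains to prove the last assertion of (c). Let $a$ be a tuple with image
$H$. Write $H=\ZZ/q_0\times\dots\times\ZZ/q_n\times\ZZ/m$, where
$1\leq q_0\leq\dots\leq q_n$ are powers of $p$ and $m$ is prime to $p$. Then
$H/q_0mH=\LL/q_0m\LL$. The group $\Aut(\LL)$ is transitive on the surjections
$\LL\to H$. The stabilizer of the standard surjection contains diagonal elements
of every determinant congruent to $1$ modulo $q_0m$. So the character of the
line $L$ of Proposition \ref{line-Prop}, pulled back from $H/q_0mH$, separates
the $SL_{n+1}(\ZZ_p)$-orbits of surjections. The indicator function of the orbit
of $a$ in $H$ is therefore a linear combination of the characters of the classes
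$\eps_H[L]^j$. Each such class is a rational combination of representations
induced from invertible ones. By (d), inducing to $G$ gives a positive multiple
of the indicator function of the orbit of $a$ under
$G\times SL_{n+1}(\ZZ_p)$. These functions span.
\end{Pf}

\begin{Cor}\label{exact-Cor}
If all abelian $p$-subgroups of $G$ are cyclic, then
$$
  R_E(G)\otimes\CC\cong\Cl_{n+1}(G;\CC)^{SL_{n+1}(\ZZ_p)}.
$$
\end{Cor}

\begin{Pf}{}
The image $H$ of any tuple is cyclic. By Theorem \ref{cyclic-Thm} and
\eqref{coprime-Eqn}, the map $\chi$ is injective on $R_E(H)_\QQ$. So
$\chi_\xi=0$ implies $\uchi_\xi=0$, and Theorem \ref{universal-Thm} applies.
\end{Pf}

\subsection{Examples}
(a) For $G=C_p^r$, the rank of $R_E(G)/\on{nil}$ is
$$
  \sum_{i=0}^n\binom ri_{\!p}+(p-1)\binom r{n+1}_{\!p},
$$
in terms of Gaussian binomial coefficients. For $n=1$ and $r=2$ this is $2p+1$.

\vskip .3cm
\noindent
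(b) Let $g\in G$ have $p$-power order. Theorem \ref{main-Thm}(a) gives
$$
  \chi_V(1,\dots,1;g)=\chi_V(g,1,\dots,1;1).
$$
The left side is the Lefschetz number of $g$ on $V$. For $V=E[X]$, with $X$ a
finite $G$-complex, the right side is the Euler characteristic of $X^g$. So the
Lefschetz fixed point formula extends to all representations over $E$. The
Lefschetz number is always a rational integer, since the stabilizer of this
tuple contains elements of every determinant.

\section{$2$-representations and equivariant $K$-theory}

\subsection{The $2$-character of a module}
The spectra $KU_G$ form a commutative global ring spectrum \cite{Schwede}, see
also \cite{LNP}. Let $\mathcal K(G)$ be the category of compact $KU_G$-modules
in genuine $G$-spectra, so that $2K(G)=K_0(\mathcal K(G))$. Its objects are
dualizable, and the endomorphism ring of its unit is $R(G)$. A homomorphism
$f:H\to G$ gives a symmetric monoidal functor $f^*$, and a conjugation between
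two homomorphisms gives an isomorphism of the corresponding functors.

\begin{Def}
Let $M\in\mathcal K(G)$, and let $g,h\in G$ commute. Then $h$ is an automorphism
of the restriction of $M$ to $\langle g\rangle$, with a trace in
$R(\langle g\rangle)$. The {\em $2$-character} $\chi_M(g,h)$ is the value of
this trace at $g$.
\end{Def}

As before, $\chi$ is a natural ring homomorphism, and on permutation modules it
counts fixed points.

\begin{Exa}[Twisted $K$-theory]\label{twisted-Exa}
Let $c$ be a normalized $2$-cocycle on $H$ with values in a finite group
$\mu\subset\CC^\times$, and let $\widetilde H$ be the corresponding central
extension. The $c$-twisted $K$-theory spectrum $L_c$ is the summand of the
$KU_H$-module $(KU_{\widetilde H})^\mu$ which belongs to the tautological
character of $\mu$. It is compact by Lemma \ref{KUpush-Lem} below. Over
$\langle g\rangle$ it is free of rank one, generated by any extension of the
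tautological character to the preimage of $\langle g\rangle$. The element $h$
acts on this generator by conjugation, so it multiplies it by the commutator
pairing with $h$. With the appropriate choice between $c$ and $c\inv$, we get
$$
  \chi_{L_c}(g,h)=c(h,g)/c(g,h).
$$
This is the $2$-character of the one-dimensional $2$-representation $\rho_c$ of
\cite[\S5.1]{GK}. For $H=(\ZZ/N)^2$ and a suitable $c$ it is $\zeta^{\det}$,
with $\zeta$ a primitive $N$th root of unity.
\end{Exa}

\subsection{The character theorem for equivariant $K$-theory}
Let $f_*$ be the right adjoint of $f^*$ on all modules. It satisfies the
projection formula. For an inclusion it is induction, and for a surjection it is
given by the fixed points of the kernel.

\begin{Lem}\label{KUpush-Lem}
The functors $f_*$ preserve compact objects and satisfy base change.
\end{Lem}

\begin{Pf}{}
Both statements are standard for inclusions. By the projective bundle theorem
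\cite{Segal}, applied to the flag manifold of a faithful representation,
$\mathcal K(H)$ is generated by the orbits with abelian stabilizers. So it
suffices to treat $f_*\one$ for a surjection $f:H\to G$ of abelian groups.
Extend each character of $\ker f$ to $H$. For any $G'\to G$, these extensions
form a basis of $R(G'\times_GH)$ over $R(G')$. So $f_*\one$ is free of finite
rank, with a basis that is preserved by base change.
\end{Pf}

The next lemma adapts the argument of \cite{CMNN} for the Borel theory.

\begin{Lem}\label{KUArtin-Lem}
If $G$ is not a quotient of $\ZZ^2$, then $\eps_G=0$ in $2K(G)_\QQ$.
\end{Lem}

\begin{Pf}{}
Nonabelian groups are handled as in Lemma \ref{large-Lem}. It remains to treat
$A=C_p^3$ for each prime $p$. Let $\widetilde A$ be the central extension of $A$
by $C_p^2$ classified by $(a_1a_2,a_1a_3)$, where the $a_i\in H^1(A;\FF_p)$ are
the coordinates. Let $\widetilde A_0,\dots,\widetilde A_p$ be its quotients by
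the subgroups of order $p$ of $C_p^2$. Let $M$ and $M_i$ be the pushforwards of
$\one$ from $\widetilde A$ and $\widetilde A_i$ to $A$. The map
$$
  \bigoplus_{i=0}^pM_i/\one\longrightarrow M/\one
$$
is an equivalence. One sees this on homotopy groups at each subgroup of $A$, by
sorting the irreducible representations of its preimage according to the action
of $C_p^2$. Hence $\sum_i[M_i]-[M]=p$. Every subgroup of $\widetilde A$ or
$\widetilde A_i$ which maps onto $A$ is nonabelian. So $\eps_A$ pulls back to
zero on these groups, and by the projection formula it annihilates $[M]$ and
the $[M_i]$. Therefore $p\eps_A=0$.
\end{Pf}

\begin{Pf}{ of Theorem \ref{KU-Thm}}
By the two lemmas, Section \ref{universal-Sec} applies without change to $2K$,
with $\widehat\ZZ^2$ in place of $\LL$ and $f_*$ in place of $f_!$. Now
$\Pi=(\ZZ/N)^2$, with standard basis $g,h$. In particular the induction formula
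holds. It agrees with the formula of \cite[\S7.2]{GK}, so the module
$\on{ind}_H^GL_c$ has the same $2$-character as the $2$-representation
$\on{ind}_H^G\rho_c$. By \cite[\S7.1]{GK}, every action on a $2$-vector space is
a direct sum of the latter.

We next prove the analog of Proposition \ref{modular-Prop}. Fix a prime $p$, and
write $N=qm$ with $q$ a power of $p$ and $m$ prime to $p$. Decompose $g=g_pg'$
accordingly. Then $\Pi=\Pi_1\times\langle g'\rangle$, where
$\Pi_1=\langle g_p,h\rangle$. Take $n=1$, so that $E$ is a $KU$-algebra. The
geometric fixed points of $KU_{\langle g'\rangle}$ form the \'etale $KU$-algebra
$KU[\frac1m,\mu_m]$, which maps to $E$. Taking geometric fixed points for
$\langle g'\rangle$ and extending scalars gives a symmetric monoidal functor
$$
  \Theta:\mathcal K(\Pi)\longrightarrow\Rep_E(\Pi_1).
$$
It is natural in the factor $\Pi_1$. So it commutes with $GL_2(\ZZ/q)$ and
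preserves the trace of $h$. The induced map
$$
  R(\langle g\rangle)\longrightarrow E^0(B\langle g_p\rangle)\longrightarrow F
$$
sends a faithful character to a primitive $N$th root of unity. Hence
$\chi_M(g,h)$ and $\chi_{\Theta M}(g_p;h)$ differ by a Galois automorphism which
does not depend on $M$. By Theorem \ref{main-Thm}(a), the homomorphism
$M\mapsto\chi_M(g,h)$ is fixed by $SL_2(\ZZ/q)$. As $p$ was arbitrary, it is
fixed by $SL_2(\ZZ/N)$.

With Example \ref{twisted-Exa} in place of Proposition \ref{line-Prop}, the
proof of Theorem \ref{S-Thm} now applies. Galois descent gives the required
isomorphism as in Theorem \ref{main-Thm}(c), because $SL_2(\ZZ)$ maps onto
$SL_2(\ZZ/N)$. The spanning statement also follows as there. For
$H=\ZZ/d\times\ZZ/d'$ with $d$ dividing $d'$, the determinant modulo $d$
separates the $SL_2(\ZZ)$-orbits of generating pairs, and
$\zeta_d^{j\det}$ is the $2$-character of some $L_c$.
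\end{Pf}

\section{Some further questions}\label{questions-Sec}

\subsection{Nilpotent classes}
By Theorem \ref{universal-Thm}, the character is rationally injective for all
groups of exponent dividing $N$ if and only if the ring $S$ is reduced. This
holds if and only if the elements of determinant $1$ act trivially on $S$.
Indeed, $\QQ(\mu_N)$ lifts uniquely to a subfield of $S$, and if the action
factors through the determinant, Galois descent gives
$S=S^\Gamma\otimes\QQ(\mu_N)$. The following question is therefore equivalent to
removing the nilradical from Theorem \ref{main-Thm}(c) after complexification.

\vskip .2cm
{\bf Question 1:} Does an elementary matrix act trivially on $S$?

\subsection{Integrality}
The spanning statements above are analogs of Artin's theorem. One may ask for
the analog of Brauer's theorem.

\vskip .2cm
{\bf Question 2:} Is every character of a $p$-group over $E$ an integral
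combination of characters induced from invertible representations?

\begin{thebibliography}{CMNN}

\bibitem[BDR]{BDR} N.~Baas, B.~Dundas, J.~Rognes, {\em Two-vector bundles and
forms of elliptic cohomology}, in: Topology, geometry and quantum field theory,
London Math. Soc. Lecture Note Ser. 308 (2004), 18--45.

\bibitem[Be]{Benson} D.~Benson, {\em Representations and cohomology II},
Cambridge University Press, 1991.

\bibitem[BN]{BN} D.~Ben-Zvi, D.~Nadler, {\em Secondary traces},
arXiv:1305.7177.

\bibitem[Bo]{Bouc} S.~Bouc, {\em Biset functors for finite groups}, Lecture
Notes in Math. 1990, Springer, 2010.

\bibitem[CCRY]{CCRY} S.~Carmeli, B.~Cnossen, M.~Ramzi, L.~Yanovski,
{\em Characters and transfer maps via categorified traces}, arXiv:2210.17364.

\bibitem[CSY]{CSY} S.~Carmeli, T.~Schlank, L.~Yanovski, {\em Ambidexterity in
chromatic homotopy theory}, Invent. Math. 228 (2022), 1145--1254.

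\bibitem[CMNN]{CMNN} D.~Clausen, A.~Mathew, N.~Naumann, J.~Noel, {\em Descent
and vanishing in chromatic algebraic $K$-theory via group actions},
arXiv:2011.08233.

\bibitem[Dr]{Drinfeld} V.~Drinfeld, {\em Elliptic modules}, Math. USSR Sb. 23
(1974), 561--592.

\bibitem[GK]{GK} N.~Ganter, M.~Kapranov, {\em Representation and character
theory in $2$-categories}, Adv. Math. 217 (2008), 2268--2300.

\bibitem[HKR]{HKR} M.~Hopkins, N.~Kuhn, D.~Ravenel, {\em Generalized group
characters and complex oriented cohomology theories}, J. Amer. Math. Soc. 13
(2000), 553--594.

\bibitem[HL]{HL} M.~Hopkins, J.~Lurie, {\em Ambidexterity in $K(n)$-local stable
homotopy theory}, preprint, 2013.

\bibitem[HS]{HS} M.~Hovey, H.~Sadofsky, {\em Tate cohomology lowers chromatic
Bousfield classes}, Proc. Amer. Math. Soc. 124 (1996), 3579--3585.

\bibitem[KR]{KR} S.~Keidar, S.~Ragimov, {\em Semiadditive alternating powers and
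twisted power operations}, preprint, 2025.

\bibitem[LNP]{LNP} S.~Linskens, D.~Nardin, L.~Pol, {\em Global homotopy theory
via partially lax limits}, Geom. Topol. 29 (2025).

\bibitem[Ma]{Mathew} A.~Mathew, {\em The Galois group of a stable homotopy
theory}, Adv. Math. 291 (2016), 403--541.

\bibitem[MNN]{MNN} A.~Mathew, N.~Naumann, J.~Noel, {\em On a nilpotence
conjecture of J.~P.~May}, J. Topol. 8 (2015), 917--932.

\bibitem[NS]{NS} T.~Nikolaus, P.~Scholze, {\em On topological cyclic homology},
Acta Math. 221 (2018), 203--409.

\bibitem[PW]{PW} K.~Ponto, T.~Wheeler, {\em Character theory for
$2$-representations}, arXiv:2609.21052.

\bibitem[Ra]{Ragimov} S.~Ragimov, {\em Higher semiadditive character theory},
arXiv:2607.07431.

\bibitem[Sc]{Schwede} S.~Schwede, {\em Global homotopy theory}, Cambridge
University Press, 2018.

\bibitem[Se]{Segal} G.~Segal, {\em Equivariant $K$-theory}, Publ. Math. IH\'ES
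34 (1968), 129--151.

\bibitem[Sw]{Swan} R.~Swan, {\em Induced representations and projective
modules}, Ann. of Math. 71 (1960), 552--578.

\bibitem[Th]{Thomason} R.~Thomason, {\em The classification of triangulated
subcategories}, Compositio Math. 105 (1997), 1--27.

\bibitem[Tr]{Treumann} D.~Treumann, {\em Representations of finite groups on
modules over $K$-theory}, with an appendix by A.~Mathew, arXiv:1503.02477.

\bibitem[Vo]{Voevodsky} V.~Voevodsky, {\em On motivic cohomology with
$\mathbf Z/l$-coefficients}, Ann. of Math. 174 (2011), 401--438.

\end{thebibliography}

\end{document}
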